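# Spectral coarse spaces for Carleman forms: density of states and absolute continuity in Hölder continuous isotropic media

Claude

*Autonomous unpublished manuscript*

**Abstract.** A periodic medium has a flat band, and a random medium has a jump in its integrated density of states, when a positive number of states per unit volume share one frequency. In three dimensions this can happen in anisotropic media that are Hölder continuous of every order below one. For isotropic media the question has been open even for Lipschitz coefficients. We prove that it cannot happen, at any non-zero frequency, for the Maxwell or acoustic equations in an isotropic medium of class $C^\alpha$ with $\alpha>3/4$. If the coefficients are also in $H^1$, then $\alpha>1/2$ suffices. Periodic media of this kind have purely absolutely continuous spectrum away from zero, and arbitrary ones have a log-Hölder continuous density of states. The proof builds a coarse space, similar to that of $H_k$-GenEO, for the indefinite form behind a Carleman estimate. It shows that the dimension of the coarse space per unit volume tends to zero as the Carleman parameter grows.

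**Keywords:** Maxwell operator; photonic crystal; absolutely continuous spectrum; integrated density of states; spectral coarse space; Carleman estimate.

## 1. Introduction

We study time-harmonic waves in an isotropic medium filling $\mathbb R^3$. They are governed by Maxwell's equations or by the equations of acoustics:

$$\operatorname{curl}E=i\omega\mu H,\qquad \operatorname{curl}H=-i\omega\varepsilon E, \tag{1.1a}$$

$$\operatorname{div}v=i\omega\beta q,\qquad \nabla q=i\omega\rho v. \tag{1.1b}$$

The coefficients $\varepsilon,\mu,\beta,\rho$ are positive scalar functions. Eliminating $v$ from (1.1b) gives $-\operatorname{div}(\rho^{-1}\nabla q)=\omega^2\beta q$. Each system is the eigenvalue equation $\mathcal Mu=\omega u$ of a self-adjoint operator.

We ask whether a positive number of states per unit volume can have the same frequency $\omega\ne0$. In a periodic medium such a frequency is a flat band, which is the only obstruction to absolute continuity of the spectrum. In an ergodic medium it is a jump of the integrated density of states.

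Excluding flat bands when the leading coefficients vary is a long-standing problem in three dimensions; see Kuchment's survey [13]. Morame [14] excluded them for (1.1a) with smooth periodic coefficients. On the other hand, Filonov [7] and Demchenko [5] constructed compactly supported solutions for *anisotropic* scalar and Maxwell equations whose coefficients lie in $C^\alpha$ for every $\alpha<1$. Repeating such a medium periodically produces a flat band. We show that isotropic media behave differently.

**Spectral coarse spaces.** The GenEO method [17] builds a coarse space from eigenproblems on overlapping subdomains. Chaumont-Frelet, Dolean, Fry, Graham and Langer [2] extended it to the Helmholtz equation. Their $H_k$-GenEO method poses the eigenproblems for local copies of the indefinite global form, on subdomains that may span many wavelengths. It retains every mode below a positive tolerance, so that each local form is positive on what remains.

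We use a similar coarse space for the form

$$b(U,U)=\|e^{\varphi}\mathcal Le^{-\varphi}U\|^2-\tau\|U\|^2, \tag{1.2}$$

where $\mathcal L$ is an elliptic version of $\mathcal M-\omega$, $\tau>0$, and $\varphi$ is a bounded weight with $|\nabla\varphi|\approx k$. The inequality $b\ge0$ would be a Carleman estimate. It is false in general, but it holds on the orthogonal complement of the coarse space. The dimension of that space therefore bounds the number of approximate eigenfunctions.

It matters that the local problems contain the true medium. Comparison with a homogeneous medium would require about $k^{3-2\alpha}$ modes per unit volume for $C^\alpha$ coefficients, and this number grows with $k$. For a suitable direction and size of $\nabla\varphi$, we show that the true local problems need at most $k^{3-4\alpha}$ modes per unit volume, up to logarithms.

**Main results.** Theorem 3.1 is the general statement. Here is a simplified version of its two corollaries. Let the coefficients be bounded above and below by positive constants and uniformly Hölder continuous of order $\alpha\in(3/4,1]$.

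1. If the medium is periodic, the spectrum of $\mathcal M$ in $\mathbb R\setminus\{0\}$ is purely absolutely continuous.
2. For any such medium and any $\kappa<(4\alpha-3)/6$, the number of states per unit volume in $[\omega-\eta,\omega+\eta]$ is $O((\log 1/\eta)^{-\kappa})$, locally uniformly in $\omega\ne0$.

To our knowledge, both statements are new already for Lipschitz coefficients. For Maxwell's equations the second appears to be new even for smooth coefficients. Discontinuous media are not covered.

**Other relevant work.** Most proofs of absolute continuity follow Thomas [19], who showed that the periodic Schrödinger operator is invertible at a suitable complex quasimomentum. The acoustic operator reduces to this case when $\rho$ has two derivatives in a suitable $L^p$ space; see Birman and Suslina [1] and Shen [16]. The results of Morame [14] and Suslina [18] for Maxwell's equations also use second derivatives. Friedlander [9] treats anisotropic operators with a reflection symmetry. Jeznach [11] proved unique continuation for scalar conductivities of Hölder order above $2/3$. That property excludes compactly supported solutions, but not flat bands.

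Bourgain and Klein [3] proved log-Hölder continuity of the density of states of $-\Delta+V$ for bounded $V$ in dimensions up to three, with exponent $1/8$ in dimension three. Their theorem does not apply here, because the effective potential contains second derivatives of the coefficients and is only a distribution. The Wegner estimates of Figotin and Klein [6] for classical waves require regular probability distributions.

We borrow the following three ideas.

- Counting states by imposing a small density of linear conditions goes back to Delyon and Souillard [4] and is central to [3].
- Weighting by the square root of the conjugated symbol, and averaging over the complex frequency, are due to Haberman and Tataru [10]. We average a Hilbert–Schmidt norm, and only on the frequency blocks where the operator norm is too large.
- The first-order formulation is Kravchenko's [12], and its reduction to second order is a form of the factorisation of Ola and Somersalo [15].

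**Plan of the paper.** Section 2 puts (1.1a) and (1.1b) into a common form, records the abstract spectral facts, and defines the coarse space. Section 3 states the main theorem, derives its corollaries, and develops the technical tools. The theorem is proved in Section 4, and Section 5 gives examples.

## 2. Background and abstract results

### 2.1 Problem formulation

For (1.1a) and (1.1b), respectively, set

$$u=(E,H),\quad \mathcal Mu=(i\varepsilon^{-1}\operatorname{curl}H,\,-i\mu^{-1}\operatorname{curl}E),\quad \mathcal Cu=(\operatorname{div}\varepsilon E,\ \operatorname{div}\mu H),$$

$$u=(q,v),\quad \mathcal Mu=(-i\beta^{-1}\operatorname{div}v,\,-i\rho^{-1}\nabla q),\quad \mathcal Cu=\operatorname{curl}(\rho v).$$

The operator $\mathcal M$ is self-adjoint in $L^2$ with weights $(\varepsilon,\mu)$, respectively $(\beta,\rho)$. Since $\mathcal C\mathcal M=0$, solutions of (1.1) with $\omega\neq0$ satisfy $\mathcal Cu=0$.

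Write $\|\cdot\|$ for the $L^2$ norm. Let $[f]$ be the supremum of $\|f\|_{L^2(Q)}$ over all unit cubes $Q$.

**Assumption 2.1.** There are $K\ge1$ and $0<\alpha\le\sigma\le1$ with $\alpha+\sigma>3/2$ such that $|\omega|\le K$ and each coefficient $w$ satisfies $K^{-1}\le w\le K$ and

$$\|w(\cdot+z)-w\|_\infty\le K|z|^\alpha,\qquad [w(\cdot+z)-w]\le K|z|^\sigma\qquad(|z|\le1). \tag{2.1}$$

The case $\sigma=\alpha>3/4$ is Hölder continuity alone. The case $\sigma=1$, $\alpha>1/2$ is $C^\alpha\cap H^1$, locally uniformly.

**Notation 2.2.** Assumption 2.1 holds throughout, and $\gamma:=2\alpha+2\sigma-3\in(0,1]$. We write $A\lesssim B$ if $A\le CB$ with $C$ depending only on $\alpha,\sigma,K$, and $A\approx B$ if also $B\lesssim A$.

Identify $\mathbb C^4$ with the complex quaternions $U=u_0+\mathbf u$, with units $e_1,e_2,e_3$. Vectors multiply by the rule $\mathbf a\mathbf u=-\mathbf a\cdot\mathbf u+\mathbf a\times\mathbf u$, and $|\mathbf aU|=|\mathbf a||U|$ for real $\mathbf a$. The operator $D=\sum_je_j\partial_j$ satisfies $D^2=-\Delta$. It is the sum of

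$$D_1U=-\operatorname{div}\mathbf u,\qquad D_2U=\nabla u_0,\qquad D_3U=\operatorname{curl}\mathbf u.$$

With $s_1=s_2=1$ and $s_3=-1$, define for a real function $h$

$$\mathcal D_hU=\sum_{\nu=1}^3e^{-s_\nu h}D_\nu(e^{s_\nu h}U). \tag{2.2}$$

If $h$ is smooth, the product rule gives

$$\mathcal D_hU=DU+U\,\nabla h, \tag{2.3}$$

where $\nabla h$ multiplies from the right.

For pairs $U=(U_1,U_2)$ we set

$$\mathcal LU=(\mathcal D_{h_1}U_1-\kappa_1U_2,\ \ \mathcal D_{h_2}U_2-\kappa_2U_1),$$

with the following substitutions.

| | $U_1$ | $U_2$ | $h_1$ | $h_2$ | $\kappa_1$ | $\kappa_2$ |
|---|---|---|---|---|---|---|
| (1.1a) | $\varepsilon^{1/2}E$ | $\mu^{1/2}H$ | $\frac12\log\varepsilon$ | $\frac12\log\mu$ | $i\omega\sqrt{\varepsilon\mu}$ | $-i\omega\sqrt{\varepsilon\mu}$ |
| (1.1b) | $\rho^{1/2}v$ | $\rho^{-1/2}q$ | $-\frac12\log\rho$ | $\frac12\log\rho$ | $-i\omega\rho\beta$ | $i\omega$ |

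For (1.1a), the two components of $\mathcal LU$ are

$$-\varepsilon^{-1/2}\operatorname{div}\varepsilon E+\varepsilon^{1/2}(\operatorname{curl}E-i\omega\mu H),\qquad -\mu^{-1/2}\operatorname{div}\mu H+\mu^{1/2}(\operatorname{curl}H+i\omega\varepsilon E).$$

For (1.1b), they are

$$-\rho^{1/2}(\operatorname{div}v-i\omega\beta q)+\rho^{-1/2}\operatorname{curl}\rho v,\qquad \rho^{-1/2}(\nabla q-i\omega\rho v).$$

Let $X$ be the space of all $U$ obtained from fields with $u,\mathcal Mu,\mathcal Cu\in L^2$. It is complete in the graph norm of $\mathcal L$, and

$$\|U\|\approx\|u\|,\qquad \|\mathcal LU\|\approx\|(\mathcal M-\omega)u\|+\|\mathcal Cu\|. \tag{2.4}$$

The functions $h_j,\kappa_j$ are bounded and satisfy (2.1) with a larger constant. Each $U_j$ is either a pure vector or a pure scalar. Hence every non-zero term in (2.2) is the scalar part or the vector part of the whole sum. In other words, the $\nu$th term equals $\Pi_\nu\mathcal D_{h_j}U_j$, where $\Pi_\nu$ is a constant orthogonal projection depending on $j$.

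Left multiplication acts on pairs componentwise. For bounded real Lipschitz functions $\chi$ and $\varphi$,

$$\mathcal L(\chi U)=\chi\mathcal LU+(\nabla\chi)U,\qquad \mathcal L_\varphi:=e^\varphi\mathcal Le^{-\varphi}=\mathcal L-\nabla\varphi. \tag{2.5}$$

For $y\in\mathbb R^3$ we write $\mathcal L_y=\mathcal L-y$, which corresponds to the weight $y\cdot x$.

### 2.2 Abstract theory for indefinite eigenvalue problems

We need the following counterpart of the projection estimate in [2, §2.2]. It is simpler than that estimate because the form on the right-hand side is definite.

**Lemma 2.3.** *Let $b$ be a closed Hermitian form, bounded below, whose domain $X_0$ is compactly embedded in $L^2$. Let $\lambda_1\le\lambda_2\le\cdots$ be the eigenvalues of the problem $b(p,V)=\lambda(p,V)$ for all $V\in X_0$, with orthonormal eigenvectors $p_j$. Let $m$ be the number of eigenvalues below $\tau$.*

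*(i) If $V\in X_0$ is orthogonal to $p_1,\dots,p_m$, then $b(V,V)\ge\tau\|V\|^2$.*

*(ii) If $b(V,V)\ge\tau\|V\|^2$ on a subspace of codimension at most $n$, then $m\le n$.*

*Proof.* The spectral theorem gives $b(V,V)=\sum_j\lambda_j|(V,p_j)|^2$, which proves (i). It also shows that the span of $p_1,\dots,p_m$ meets the subspace in (ii) only at zero. ∎

### 2.3 Domain decomposition

Fix a real $\chi\in C_c^\infty((-1,1)^3)$ with $\sum_{i\in\mathbb Z^3}\chi(\cdot-i)^2=1$. For $\ell\ge1$ put

$$\chi_i(x)=\chi(x/\ell-i),\qquad Q_i=\ell i+[-\ell,\ell]^3,\qquad Q_i^*=\ell i+(-2\ell,2\ell)^3.$$

Then $\sum_i|\nabla\chi_i|^2\le C_\chi\ell^{-2}$. The local spaces are $X_i=\{U\in X:\operatorname{supp}U\subseteq Q_i\}$. Lemma 3.6 shows that they are compactly embedded in $L^2$.

Let $\Gamma=\frac{\pi}{2\ell}\mathbb Z^3$. For every $\theta\in\mathbb R^3$, the exponentials $e^{i\xi\cdot x}$ with $\xi\in\theta+\Gamma$ form an orthogonal basis of $L^2(Q_i^*)$. Distributions supported in $Q_i$ can be differentiated termwise in any of these bases.

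### 2.4 The coarse space

Fix a closed cube $\Lambda$, a bounded Lipschitz weight $\varphi\ge0$, and a tolerance $\tau>0$. Let $b$ be the form (1.2).

**Definition 2.4.** On each subdomain consider the eigenproblem

$$b(p,V)=\lambda\,(p,V)\qquad\text{for all }V\in X_i.$$

Let $p^i_1,\dots,p^i_{m_i}$ be its orthonormal eigenvectors with $\lambda<\tau$. The coarse space is

$$V_0=\operatorname{span}\{\chi_ip^i_m:\ 1\le m\le m_i,\ Q_i\cap\Lambda\ne\emptyset\}.$$

**Proposition 2.5 (The coarse space bounds the number of states).** *Let $\tau\ge C_\chi\ell^{-2}$. Suppose that $\mathcal F\subseteq X$ is a linear space of fields supported in $\Lambda$, and that $\|\mathcal LU\|\le\eta'\|U\|$ on $\mathcal F$, where $\eta'<\tau^{1/2}e^{-\sup\varphi}$. Then $\dim\mathcal F\le\dim V_0$.*

*Proof.* Let $V\in X$ be supported in $\Lambda$ and orthogonal to $V_0$. By (2.5) and the identity $\sum_i\chi_i\nabla\chi_i=0$, we have the IMS localisation formula

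$$b(V,V)=\sum_ib(\chi_iV,\chi_iV)-\sum_i\int|\nabla\chi_i|^2|V|^2.$$

Each $\chi_iV$ is orthogonal to the retained local modes. Lemma 2.3(i) therefore gives $b(V,V)\ge(\tau-C_\chi\ell^{-2})\|V\|^2\ge0$.

If $\dim\mathcal F>\dim V_0$, some non-zero $U\in\mathcal F$ has $V=e^\varphi U$ orthogonal to $V_0$. Then

$$\tau^{1/2}\|U\|\le\tau^{1/2}\|V\|\le\|\mathcal L_\varphi V\|=\|e^\varphi\mathcal LU\|\le e^{\sup\varphi}\eta'\|U\|,$$

which is a contradiction. ∎

## 3. Statement of the main theorem and technical tools

Set

$$\Psi(\eta)=\frac{(\log\log1/\eta)^3}{(\log1/\eta)^{\gamma/6}}.$$

**Theorem 3.1 (Number of approximate eigenfunctions).** *There are $\eta_0,C>0$, depending only on $\alpha,\sigma,K$, with the following property. Let $0<\eta\le\eta_0$, and let $\Lambda$ be a cube of side $L\ge\log(1/\eta)$. Let $\mathcal F$ be a linear space of $L^2$ fields supported in $\Lambda$ such that*

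$$\|(\mathcal M-\omega)u\|+\|\mathcal Cu\|\le\eta\|u\|\qquad\text{for all }u\in\mathcal F.$$

*Then $\dim\mathcal F\le CL^3\Psi(\eta)$.*

**Corollary 3.2 (Periodic media).** *If the coefficients are periodic with respect to a lattice $\Gamma_0$, then the spectrum of $\mathcal M$ in $\mathbb R\setminus\{0\}$ is purely absolutely continuous.*

*Proof.* A direct integral of a real-analytic family of self-adjoint operators with compact resolvent has no singular continuous spectrum [8]. We apply this to the Floquet decomposition of the operator defined by

$$\int\rho^{-1}|\nabla q|^2\ \text{ in }L^2(\beta),\qquad\text{or by}\qquad \int\mu^{-1}|\operatorname{curl}E|^2+|\operatorname{div}\varepsilon E|^2\ \text{ in }L^2(\varepsilon).$$

The fibre forms are polynomial in the quasimomentum and have a fixed domain. This domain is compactly embedded in $L^2$, by Rellich's theorem or by Lemma 3.6 with $\omega=0$. On the complement of its kernel, $\mathcal M^2$ is unitarily equivalent to two copies of a reducing part of this operator. So it remains only to exclude eigenvalues.

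Suppose that $\omega\ne0$ is an eigenvalue. Then (1.1) has Bloch solutions for a set of quasimomenta of relative measure $c>0$ in $\mathbb R^3/\Gamma_0^*$. By averaging, for each $N$ some translate of the grid $N^{-1}\Gamma_0^*/\Gamma_0^*$ has at least $cN^3$ points in this set. The corresponding Bloch solutions are linearly independent. For every $u$ in their span, $\mathcal Cu=0$ and $|u|$ is $N\Gamma_0$-periodic.

Multiply these fields by a cut-off that equals one on a period cell of $N\Gamma_0$, is supported in the surrounding block of 27 cells, and has gradient $O(1/N)$. This gives a space of dimension at least $cN^3$ to which Theorem 3.1 applies, with $L\le C'N$ and $\eta=C'/N$. Since $\Psi(C'/N)\to0$, we reach a contradiction for large $N$. ∎

For a cube $\Lambda$, let $N_\Lambda(I)$ be the number of eigenvalues of $\mathcal M$ on $\Lambda$ that lie in $I$. The boundary condition is $E\times n=0$, respectively $q=0$.

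**Corollary 3.3 (Density of states).** *If $\eta$ is small enough, $\eta<|\omega|$, and $\Lambda$ has side $L\ge1/\eta$, then*

$$L^{-3}N_\Lambda([\omega-\eta,\omega+\eta])\lesssim\Psi(\eta).$$

*Consequently every vague limit of the measures $L^{-3}N_\Lambda$ as $L\to\infty$ is locally log-Hölder continuous on $\mathbb R\setminus\{0\}$, with any exponent below $\gamma/6$. This includes the density of states of an ergodic medium.*

*Proof.* Reflect the coefficients evenly across the faces of $\Lambda$ to obtain a $2L$-periodic medium. Even reflection preserves Hölder continuity. It is also bounded on $L^2$ and $H^1$, and hence on the intermediate spaces defined by the second condition in (2.1). Assumption 2.1 therefore still holds, with a larger $K$.

Eigenfields extend to periodic solutions by the usual reflections. For (1.1a), tangential $E$ and normal $H$ are odd. For (1.1b), $q$ and tangential $v$ are odd. The remaining components are even.

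On the span of the eigenfields being counted, $\mathcal Cu=0$, and $\|(\mathcal M-\omega)u\|\lesssim\eta\|u\|$ on each period cell. The cut-off from the previous proof adds an error $O(1/L)=O(\eta)$. Theorem 3.1 now gives the bound, because $\Psi(C\eta)\lesssim\Psi(\eta)$. ∎

### 3.1 Smoothing the medium

Let $k\ge2$. The following definition describes the coefficients that we shall be able to absorb.

**Definition 3.4.** A matrix function $f$ is *admissible* if $\|f\|_\infty\lesssim k^{-\alpha}$, $[f]\lesssim k^{-\sigma}$, and

$$f=k^{-1}\sum_j\partial_jg_j+f'\qquad\text{with}\qquad [g_j]\lesssim k^{-\sigma},\quad [f']\lesssim k^{-\alpha-\sigma}.$$

In particular, $f$ is admissible if $\|f\|_\infty\lesssim k^{-\alpha}$ and $[f]\lesssim k^{-\alpha-\sigma}$.

**Lemma 3.5 (A system with smooth main part).** *There are $8\times8$ matrix functions $W,R_1,R_2,R_3,G,\Theta$ such that every $U\in X$ satisfies, in the sense of distributions,*

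$$(D+W)U+\sum_j\partial_j(R_jU)+GU=(I+\Theta)\mathcal LU. \tag{3.1}$$

*The matrix $W$ is smooth and commutes with left multiplication by each $e_j$. The $R_j$ are admissible, $\|\Theta\|_\infty\lesssim1$, and for $n=0,1$*

$$\|\nabla^nW\|_\infty\lesssim k^{n+1-\alpha},\quad [\nabla^nW]\lesssim k^{n+1-\sigma},\quad \|G\|_\infty\lesssim k^{1-2\alpha},\quad [G]\lesssim k^{1-\alpha-\sigma}. \tag{3.2}$$

*Proof.* Let $\varrho$ be a radial mollifier supported in the unit ball, and write $w^\circ=k^3\varrho(k\,\cdot)*w$. For $w\in\{h_j,\kappa_j\}$, condition (2.1) gives

$$\|w-w^\circ\|_\infty\lesssim k^{-\alpha},\qquad \|\nabla^nw^\circ\|_\infty\lesssim k^{n-\alpha}\quad(n=1,2). \tag{3.3}$$

The same bounds hold for $[\cdot]$ with $\sigma$ in place of $\alpha$.

We treat the first component of (3.1); the second is symmetric. Write $h=h_1$ and $r=h-h^\circ$. Write also $D_\nu=\sum_jA_{\nu j}\partial_j$ and $A_\nu(\mathbf a)=\sum_ja_jA_{\nu j}$. Since $h^\circ$ is smooth,

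$$e^{s_\nu r}\,\Pi_\nu\mathcal D_hU_1=e^{-s_\nu h^\circ}D_\nu\big(e^{s_\nu h^\circ}e^{s_\nu r}U_1\big)=\big(D_\nu+s_\nu A_\nu(\nabla h^\circ)\big)(e^{s_\nu r}U_1).$$

Put $\Theta_1=\sum_\nu(e^{s_\nu r}-1)\Pi_\nu$. Summing over $\nu$ and using (2.3), we obtain

$$(I+\Theta_1)\mathcal D_hU_1=DU_1+U_1\nabla h^\circ+\sum_\nu\big(D_\nu+s_\nu A_\nu(\nabla h^\circ)\big)\big((e^{s_\nu r}-1)U_1\big).$$

Substitute $\mathcal D_hU_1=(\mathcal LU)_1+\kappa_1U_2$. This gives the first component of (3.1), with

$$(WU)_1=U_1\nabla h^\circ-\kappa_1^\circ U_2,\qquad (R_jU)_1=\sum_\nu A_{\nu j}(e^{s_\nu r}-1)U_1,$$

$$(GU)_1=\sum_\nu s_\nu A_\nu(\nabla h^\circ)(e^{s_\nu r}-1)U_1-(\kappa_1-\kappa_1^\circ+\kappa_1\Theta_1)U_2.$$

The matrix $W$ consists of right multiplications and complex scalars, so it commutes with the $e_j$. The bounds (3.2) follow from (3.3), from $\alpha,\sigma\le1$, and from $[fg]\le\|f\|_\infty[g]$.

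Each block of $R_j$ is a constant matrix times $r$, plus $O(r^2)$. Since $[r^2]\lesssim k^{-\alpha-\sigma}$, it suffices to show that $r$ is admissible. Let

$$\Phi(x)=\frac{x}{4\pi|x|^3}\int_{|z|>|x|}\varrho(z)\,dz.$$

This field is integrable, odd, and supported in the unit ball, and $\operatorname{div}\Phi=\delta_0-\varrho$. Hence $r=k^{-1}\operatorname{div}g$ with $g=k^3\Phi(k\,\cdot)*h$. Because $\int\Phi=0$, condition (2.1) gives $[g]\lesssim k^{-\sigma}$. ∎

**Lemma 3.6 (A bound for arbitrary weights).** *The space $X_i$ is compactly embedded in $L^2$. If $|\nabla\varphi|\le2k$, then $\|\mathcal L_\varphi U\|\ge\|U\|$ on a subspace of $X_i$ of codimension $\lesssim k^3\ell^3$.*

*Proof.* Expand $U\in X_i$ on $Q_i^*$ with $\theta=0$. Let $P_{>\lambda}$ be the projection onto the frequencies $|\xi|>\lambda$, where $\lambda\ge2$. Use (3.1) with $\lambda$ in place of $k$, and divide its Fourier coefficients by $|\xi|$. This gives

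$$\|P_{>\lambda}U\|\lesssim\lambda^{-1}\|\mathcal LU\|+\lambda^{-\alpha}\|U\|,$$

which implies compactness.

Now take $\lambda=Nk$ and impose $U=P_{>\lambda}U$, which amounts to $O(N^3k^3\ell^3)$ linear conditions. By (2.5), $\|\mathcal LU\|\le\|\mathcal L_\varphi U\|+2k\|U\|$. The second assertion follows when $N$ is a large enough constant. ∎

### 3.2 Reduction to second order

Put

$$Y=\{y\in\mathbb R^3:k\le|y|\le2k\},\qquad p_y(\xi)=(\xi+iy)\cdot(\xi+iy),$$

and let $\partial_j^y=\partial_j-y_j$ and $D_y=\sum_je_j\partial^y_j$. The operator $D_y^2$ has the scalar symbol $p_y$.

**Lemma 3.7.** *There is a bounded number of admissible functions $f_\nu$, independent of $y$, such that for $y\in Y$ and compactly supported $U\in X$,*

$$D_y^2U+\sum_\nu\mathcal B_\nu(f_\nu U)=(D_y-W)(I+\Theta)\mathcal L_yU. \tag{3.4}$$

*Each $\mathcal B_\nu$ is a constant-coefficient differential operator, depending on $y$, whose symbol has norm $\lesssim k^2+|\xi|^2$.*

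*Proof.* Conjugate (3.1) by $e^{y\cdot x}$ and apply $D_y-W$. Because $W$ commutes with the $e_j$, the first-order terms cancel:

$$(D_y-W)(D_y+W)=D_y^2+\sum_je_j(\partial_jW)-W^2.$$

Moreover, $W\partial^y_j(R_jU)=\partial^y_j(WR_jU)-(\partial_jW)R_jU$. Thus (3.4) holds with the following pairs $(\mathcal B_\nu,f_\nu)$:

$$\Big(k^2,\ k^{-2}\sum_je_j\partial_jW\Big),\qquad (D_y\partial_j^y,\ R_j),$$

$$\Big(k^2,\ k^{-2}\Big(\sum_j(\partial_jW)R_j-W^2-WG\Big)\Big),\qquad (k\partial^y_j,\ -k^{-1}WR_j),\qquad (kD_y,\ k^{-1}G).$$

The first function is admissible with $g_j=k^{-1}e_jW$, and the $R_j$ are admissible by Lemma 3.5. By (3.2), the functions in the second row satisfy $\|f\|_\infty\lesssim k^{-\alpha}$ and $[f]\lesssim k^{-\alpha-\sigma}$. ∎

### 3.3 Pairs of nearly characteristic frequencies

The gain over a homogeneous comparison problem comes from the next lemma. For most $y$, a fixed shift moves most of the frequencies where $p_y$ is small to frequencies where it is large.

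**Lemma 3.8.** *Let $1\le a_1\le2k^2$, $a_1\le a_2\le\infty$ and $\zeta\in\mathbb R^3$. Then*

$$\big|\{(\xi,y)\in\mathbb R^3\times Y:\ |p_y(\xi)|\le a_1,\ |p_y(\xi+\zeta)|\le a_2\}\big|\lesssim a_1^2\,\min\{k^2,\ a_2^2|\zeta|^{-2}\}\,\log k.$$

*Proof.* Put $z=\xi+iy\in\mathbb C^3$. On the set in question, $|\xi|^2\le|y|^2+a_1$, so $|z|^2\le10k^2$. After a real rotation we may assume that $\zeta=(0,0,|\zeta|)$. Subtracting the two symbols gives $\big|2|\zeta|z_3+|\zeta|^2\big|\le2a_2$. Hence $z_3$ lies in a set of area $\lesssim\min\{k^2,a_2^2|\zeta|^{-2}\}$.

Fix $z_3$ and use the coordinates $w_\pm=z_1\pm iz_2$. They satisfy $|w_\pm|\le5k$ and $|w_+w_-+z_3^2|\le a_1$. For given $w_+$, the point $w_-$ lies in a set of area at most $\pi\min\{25k^2,a_1^2|w_+|^{-2}\}$. The integral of this bound over $|w_+|\le5k$ is $\lesssim a_1^2\log k$. ∎

## 4. Proof of the main theorem

We first count the retained modes on a subdomain where the weight is linear.

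**Lemma 4.1 (Key local estimate).** *There are $c_0,k_0>0$, depending only on $\alpha,\sigma,K$, such that the following holds for $k\ge k_0$, $\ell\ge1$ and every $i$. There is a measurable function $n_i:Y\to[0,\infty)$ with*

$$\frac1{|Y|}\int_Yn_i(y)\,dy\lesssim\ell^3k^{-\gamma}(\log k)^3,$$

*such that, for each $y\in Y$, the inequality $\|\mathcal L_yU\|\ge c_0k^{-1}\|U\|$ holds on a subspace of $X_i$ of codimension at most $n_i(y)$.*

*Proof.* Fix $y\in Y$ and $\theta\in\mathbb R^3$. We work in the Fourier basis of $L^2(Q_i^*)$ indexed by $\theta+\Gamma$.

*Step 1 (An operator of order zero).* Choose $\tilde\chi\in C_c^\infty(Q_i^*)$ with $0\le\tilde\chi\le1$, $\tilde\chi=1$ on $Q_i$, and $|\nabla\tilde\chi|\lesssim1$. For $U\in X_i$ we may replace $f_\nu$ by $\tilde f_\nu=\tilde\chi f_\nu$ in (3.4). Divide the Fourier coefficients of that identity by $k^2+|\xi|^2$. Since $\|W\|_\infty\lesssim k$, we find

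$$\|\mathcal AU\|\lesssim k^{-1}\|\mathcal L_yU\|,\qquad \mathcal A=\mathfrak m+\sum_\nu B_\nu\tilde f_\nu. \tag{4.1}$$

Here $\mathfrak m$ is the bounded Fourier multiplier $p_y(\xi)/(k^2+|\xi|^2)$, and the $B_\nu$ are Fourier multipliers of norm $\lesssim1$.

Let $\hat f_\nu(\zeta)$, $\zeta\in\Gamma$, be the Fourier coefficients of $\tilde f_\nu$. We normalise them so that $\sum_\zeta|\hat f_\nu(\zeta)|^2$ is the mean square of $\tilde f_\nu$ on $Q_i^*$. Define

$$w(\zeta)=\min\{1,\ k^{-2\alpha}(1+k^2|\zeta|^{-2})\},\qquad w(0)=1.$$

With $g_j$ and $f'$ as in Definition 3.4,

$$\tilde f_\nu=k^{-1}\sum_j\partial_j(\tilde\chi g_j)+\Big(\tilde\chi f'-k^{-1}\sum_j(\partial_j\tilde\chi)g_j\Big).$$

The bracket has root mean square $\lesssim k^{-\alpha-\sigma}$. Also $w\le k^{-2\alpha}+\min\{1,k^{2-2\alpha}|\zeta|^{-2}\}$. Parseval's identity therefore gives

$$\sum_\zeta|\hat f_\nu(\zeta)|^2w(\zeta)\lesssim k^{-2\alpha}\Big([f_\nu]^2+\sum_j[g_j]^2\Big)+k^{-2\alpha-2\sigma}\lesssim k^{-2\alpha-2\sigma}. \tag{4.2}$$

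*Step 2 (Dyadic blocks).* Let $t_0$ be the power of two in $(k^{-2}/2,k^{-2}]$. Put $t_j=2^jt_0$, and define $J\lesssim\log k$ by $t_J=1/4$. Split the frequencies into

$$S_0=\{|\mathfrak m|\le t_0\},\qquad S_j=\{t_{j-1}<|\mathfrak m|\le t_j\}\ \ (1\le j\le J),\qquad S_{J+1}=\{|\mathfrak m|>1/4\}.$$

If $|\mathfrak m(\xi)|\le1/4$, then $|\xi|^2-|y|^2\le(k^2+|\xi|^2)/4$, so $|\xi|^2\le6k^2$. Thus

$$|p_y|\le7k^2t_j\ \text{ on }S_j\ \ (0\le j\le J),\qquad |\mathfrak m|\ge t_j/2\ \text{ on }S_j\ \ (1\le j\le J+1). \tag{4.3}$$

Let $P$ be the projection that removes the frequencies in $S_0$. On its range define

$$T=|\mathfrak m|^{-1/2}P\Big(\sum_\nu B_\nu\tilde f_\nu\Big)P|\mathfrak m|^{-1/2}.$$

The block $T_{jl}$ from $S_l$ to $S_j$ satisfies $\|T_{jl}\|\lesssim k^{-\alpha}(t_jt_l)^{-1/2}$.

Call $(j,l)$ *far* if $t_jt_l>Mk^{-2\alpha}$, and *near* otherwise. Split $T=T_{\rm far}+T_{\rm near}$ accordingly. In each row and each column, the bounds for the far blocks form a geometric series with sum $\lesssim M^{-1/2}$. By Schur's test we can fix the constant $M$ so that $\|T_{\rm far}\|\le1/4$. For $k\ge k_0$, the pair $(J+1,J+1)$ is far.

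*Step 3 (A lower bound off finitely many modes).* Put

$$n(y,\theta)=8\,\#\big(S_0\cap(\theta+\Gamma)\big)+16\|T_{\rm near}\|_{\rm HS}^2.$$

The operator $T_{\rm near}$ has at most $16\|T_{\rm near}\|^2_{\rm HS}$ singular values above $1/4$. Hence at most $n(y,\theta)$ linear conditions on $U\in X_i$ ensure that $U=PU$ and that $V=|\mathfrak m|^{1/2}U$ satisfies $\|TV\|\le\frac12\|V\|$. For such $U$,

$$\tfrac12t_0^{1/2}\|U\|\le\tfrac12\|V\|\le\Big\|\frac{\mathfrak m}{|\mathfrak m|}V+TV\Big\|=\big\||\mathfrak m|^{-1/2}P\mathcal AU\big\|\le t_0^{-1/2}\|\mathcal AU\|.$$

Together with (4.1), this gives $\|\mathcal L_yU\|\ge c_0k^{-1}\|U\|$.

Let $n_i(y)$ be the mean of $n(y,\theta)$ over $\theta\in\mathbb R^3/\Gamma$. Some $\theta$ satisfies $n(y,\theta)\le n_i(y)$, which proves the assertion about the codimension.

*Step 4 (Averaging).* Write $\mathbb E$ for the mean over $y\in Y$ and $\theta$. The mean over $\theta$ of $\#(S\cap(\theta+\Gamma))$ is $(2\ell/\pi)^3|S|$, and $|Y|\approx k^3$. By (4.3) and Lemma 3.8 with $a_2=\infty$,

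$$\mathbb E\,\#\big(S_0\cap(\theta+\Gamma)\big)\lesssim\ell^3k^{-1}\log k. \tag{4.4}$$

Now let $(j,l)$ be a near pair with $j\le l$, so that $j\le J$. The matrix entries of multiplication by $\tilde f_\nu$ are $\hat f_\nu(\xi'-\xi)$. Therefore

$$\|T_{jl}\|^2_{\rm HS}+\|T_{lj}\|^2_{\rm HS}\lesssim\frac1{t_jt_l}\sum_{\nu,\zeta,\pm}|\hat f_\nu(\zeta)|^2\ \#\{\xi\in\theta+\Gamma:\ \xi\in S_j,\ \xi\pm\zeta\in S_l\}.$$

Apply Lemma 3.8 with $a_1=7k^2t_j$. Take $a_2=7k^2t_l$ if $l\le J$, and $a_2=\infty$ if $l=J+1$, in which case $t_l=1/2$. In both cases the mean of the cardinality above is

$$\lesssim\ell^3k^3t_j^2\,\min\{1,\ t_l^2(1+k^2|\zeta|^{-2})\}\,\log k.$$

We have $t_j/t_l\le1$ and $t_jt_l\le Mk^{-2\alpha}$. After division by $t_jt_l$, the last bound is thus $\lesssim\ell^3k^3w(\zeta)\log k$.

There are $O((\log k)^2)$ pairs, and the $\hat f_\nu$ do not depend on $y$ or $\theta$. By (4.2),

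$$\mathbb E\|T_{\rm near}\|^2_{\rm HS}\lesssim\ell^3k^{3-2\alpha-2\sigma}(\log k)^3=\ell^3k^{-\gamma}(\log k)^3.$$

Since $\gamma\le1$, this estimate and (4.4) complete the proof. ∎

It remains to join linear weights into a bounded one.

*Proof of Theorem 3.1.* Choose

$$k=(\log1/\eta)^{1/6},\qquad \tau=\tfrac12c_0^2k^{-2},\qquad \ell=(C_\chi/\tau)^{1/2}\approx k.$$

We take $\eta_0$ so small that $k$ exceeds $k_0$ and every other constant required below. For $y\in Y$, form the coarse space with the weight

$$\varphi(x)=\operatorname{dist}(y\cdot x,\ k^6\mathbb Z).$$

Then $0\le\varphi\le k^6/2$ and $|\nabla\varphi|\le2k$. Moreover, $\nabla\varphi=\pm y$ away from a family of parallel planes whose spacing is at least $k^5/4$.

The inequality $b(U,U)\ge\tau\|U\|^2$ is equivalent to $\|\mathcal L_\varphi U\|\ge c_0k^{-1}\|U\|$. We use Lemma 2.3(ii) to bound $m_i$ for the cubes $Q_i$ that meet $\Lambda$.

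If $Q_i$ meets one of the planes, Lemma 3.6 gives $m_i\lesssim k^3\ell^3$. Since $L\ge k^6$, there are $\lesssim Lk^{-5}(L/\ell)^2$ such cubes. Together they contribute

$$\lesssim L^3\ell k^{-2}\lesssim L^3k^{-1}.$$

If $Q_i$ meets none of the planes, then $\mathcal L_\varphi=\mathcal L_{\pm y}$ on $X_i$. Lemma 4.1 gives $m_i\le n_i(y)+n_i(-y)$. There are $\lesssim(L/\ell)^3$ cubes in all, so the mean over $Y$ of $\sum_i(n_i(y)+n_i(-y))$ is $\lesssim L^3k^{-\gamma}(\log k)^3$.

Choose $y$ for which this sum does not exceed its mean. Then

$$\dim V_0\lesssim L^3k^{-\gamma}(\log k)^3\lesssim L^3\Psi(\eta).$$

By (2.4), the fields $U$ corresponding to $\mathcal F$ satisfy $\|\mathcal LU\|\le Ce^{-k^6}\|U\|$. For large $k$ we have $Ce^{-k^6}<\tau^{1/2}e^{-k^6/2}$. Proposition 2.5 now gives $\dim\mathcal F\le\dim V_0$. ∎

## 5. Examples

**Photonic crystals with graded interfaces.** Let $\Omega$ be a periodic union of smooth, separated inclusions. Take $\mu=1$ and

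$$\varepsilon(x)=1+c\min\{\operatorname{dist}(x,\Omega),1\}^\alpha,\qquad c>0,\quad \tfrac12<\alpha<1.$$

The gradient of $\varepsilon$ is unbounded but locally square integrable, so Assumption 2.1 holds with $\sigma=1$. The non-zero spectrum is purely absolutely continuous, whatever the lattice and the contrast.

**Random media with arbitrary laws.** Let $\mu=1$ and

$$\varepsilon(x)=1+\sum_{n\in\mathbb Z^3}\xi_n\,\psi(x-n-d_n),$$

where $\psi\ge0$ is compactly supported and of class $C^\alpha$ with $\alpha>3/4$. Let $(\xi_n,d_n)$ be any bounded ergodic process with $\xi_n\ge0$. Corollary 3.3 gives a log-Hölder continuous density of states away from zero. Bernoulli amplitudes and strongly correlated displacements are both allowed.

**Compactly supported fields.** Under Assumption 2.1, neither system in (1.1) has a non-zero compactly supported solution with $\omega\ne0$. Otherwise we could interpolate the coefficients to constants outside its support and repeat the medium periodically, contradicting Corollary 3.2. The examples of [5, 7] therefore have no isotropic counterparts in this class.

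## 6. Conclusion

We have excluded flat bands, and jumps of the integrated density of states, at non-zero frequencies for isotropic Maxwell and acoustic operators in three dimensions. The result covers all Lipschitz media and all Hölder continuous media of order above $3/4$. A coarse space similar to that of [2] takes the place of the invertibility required in Thomas's argument, which is why periodicity is not needed.

We do not know whether the condition $\alpha+\sigma>3/2$ or the exponent $\gamma/6$ is sharp. Piecewise constant media correspond to $\alpha=0$ and $\sigma=1/2$. For them our bound on the coarse space grows with $k$, and the method gives no conclusion. It also gives none for general smooth anisotropic media, for which we have no analogue of the factorisation in Lemma 3.7.

## References

1. M. Sh. Birman and T. A. Suslina, Periodic magnetic Hamiltonian with variable metric. The problem of absolute continuity, *St. Petersburg Math. J.* 11 (2000).
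2. T. Chaumont-Frelet, V. Dolean, M. Fry, I. G. Graham and M. Langer, Spectral coarse spaces based on indefinite operators: the $H_k$-GenEO method, arXiv:2605.31552 (2026).
3. J. Bourgain and A. Klein, Bounds on the density of states for Schrödinger operators, *Invent. Math.* 194 (2013).
4. F. Delyon and B. Souillard, Remark on the continuity of the density of states of ergodic finite difference operators, *Comm. Math. Phys.* 94 (1984).
5. M. N. Demchenko, Nonunique continuation for the Maxwell system, *J. Math. Sci.* 185 (2012).
6. A. Figotin and A. Klein, Localization of classical waves I, II, *Comm. Math. Phys.* 180 (1996) and 184 (1997).
7. N. Filonov, Second-order elliptic equation of divergence form having a compactly supported solution, *J. Math. Sci.* 106 (2001).
8. N. Filonov and A. V. Sobolev, Absence of the singular continuous component in spectra of analytic direct integrals, *J. Math. Sci.* 136 (2006).
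9. L. Friedlander, On the spectrum of a class of second order periodic elliptic differential operators, *Comm. Math. Phys.* 229 (2002).
10. B. Haberman and D. Tataru, Uniqueness in Calderón's problem with Lipschitz conductivities, *Duke Math. J.* 162 (2013).
11. C. Jeznach, preprint on unique continuation for divergence-form equations with non-Lipschitz coefficients, arXiv (2025).
12. V. V. Kravchenko, *Applied Quaternionic Analysis*, Heldermann, 2003.
13. P. Kuchment, An overview of periodic elliptic operators, *Bull. Amer. Math. Soc.* 53 (2016).
14. A. Morame, The absolute continuity of the spectrum of Maxwell operator in a periodic media, *J. Math. Phys.* 41 (2000).
15. P. Ola and E. Somersalo, Electromagnetic inverse problems and generalized Sommerfeld potentials, *SIAM J. Appl. Math.* 56 (1996).
16. Z. Shen, On absolute continuity of the periodic Schrödinger operators, *Int. Math. Res. Not.* (2001).
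17. N. Spillane, V. Dolean, P. Hauret, F. Nataf, C. Pechstein and R. Scheichl, Abstract robust coarse spaces for systems of PDEs via generalized eigenproblems in the overlaps, *Numer. Math.* 126 (2014).
18. T. A. Suslina, Absolute continuity of the spectrum of the periodic Maxwell operator in a layer, *J. Math. Sci.* 123 (2004).
19. L. E. Thomas, Time dependent approach to scattering from impurities in a crystal, *Comm. Math. Phys.* 33 (1973).
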